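\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\iota}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\less}{\smallsetminus}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\MS}{\medskip}
\newcommand{\NI}{\noindent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

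\begin{document}
\title[Symplectic balls in convex bodies]{Symplectic embeddings of balls
into $4$-dimensional convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symplectic embedding, symplectic isotopy, convex body, inflation,
linking number}

\begin{abstract}
We extend the method of blowing up and inflating to $4$-dimensional domains
whose boundary has no symmetry. We prove that the space of symplectic
embeddings of a ball of any size into a strictly convex body $X\subset\R^4$
is empty or weakly homotopy equivalent to $U(2)$, provided that at each point
of $\p X$ the ratio of any two principal curvatures is less than $3+2\sqrt3$.
In particular this space is connected. By contrast, there are convex bodies
arbitrarily close to the round ball in which embeddings of an ellipsoid, or
of two balls, are not unique up to isotopy.
\end{abstract}
\maketitle

\section{Introduction.}

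Identify $(\R^4,\om_0)$ with $\C^2$, and write
$$
E(a,b):=\Bigl\{\frac{\pi|z_1|^2}a+\frac{\pi|z_2|^2}b\le1\Bigr\},
\qquad B(c):=E(c,c).
$$
For compact domains $U$ and $X$ let $\Emb(U,X)$ be the space of symplectic
embeddings of $U$ into the interior of $X$, with the $C^\infty$ topology.

The symplectic camel theorem \cite{MT} shows that $\Emb(B(c),X)$ can be
disconnected when $X$ is star-shaped: a ball may be unable to pass through a
narrow part of $X$. We study the question of whether this can happen when $X$
is convex. (See \cite[\S8.2]{Sch} for a survey of such isotopy problems.)
McDuff proved connectedness when $X$ is a ball \cite{M1}, and then for
embeddings of one ellipsoid into another \cite{M}. Cristofaro-Gardiner
\cite[Prop.~1.5]{CG} extended this to embeddings of a concave toric domain
into a convex toric domain. These proofs collapse the boundary of an
approximation to $X$ to a chain of spheres, and so they need the torus action.
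As far as we know, connectedness for all $c$ has not been established for any
open set of convex bodies. The following theorem does this.

Let $X$ be a convex body with smooth boundary $Y$ and outward unit normal $n$,
and suppose that the shape operator $\Pi=dn$ is positive definite. The
characteristics of $Y$ are tangent to $e:=in$. Consider the condition
\begin{equation}\label{eq:star}
|\Pi e|<\langle \Pi e,e\rangle+\langle \Pi v,v\rangle
\quad\mbox{for all unit vectors } v\in TY \mbox{ orthogonal to } e.
\end{equation}
This condition is $C^2$-open.

\begin{thm}\label{thm:1}
Suppose that $X$ satisfies (\ref{eq:star}), and that $\Emb(B(c),X)$ is
nonempty. Then $\Emb(B(c),X)$ is path connected. Moreover the map
$\io\mapsto d\io(0)$ is a weak homotopy equivalence from this space to
$Sp(4,\R)\simeq U(2)$.
\end{thm}

\begin{cor}\label{cor:1}
Suppose that the least and greatest principal curvatures of $Y$ satisfy
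$0<k_-\le k_+<(3+2\sqrt3)\,k_-$ at each point. Then:

\NI{\rm (i)} any two embeddings of $B(c)$ into $\Int X$ differ by a compactly
supported Hamiltonian isotopy of $\Int X$;

\NI{\rm (ii)} the open ball whose capacity is the Gromov width of $X$ embeds
in $\Int X$.
\end{cor}

\begin{proof}[Proof of Corollary]
Since $(k_+-\Pi)(\Pi-k_-)\ge0$, we have
$$
|\Pi e|-\langle\Pi e,e\rangle\le|\Pi e|-\frac{|\Pi e|^2+k_+k_-}{k_++k_-}
\le\frac{(k_+-k_-)^2}{4(k_++k_-)}<k_-.
$$
Thus (\ref{eq:star}) holds, and (i) follows by isotopy extension. For (ii),
take embeddings of balls whose capacities increase to the Gromov width, and
use (i) to make each of them extend the previous one.
\end{proof}

For toric targets the ball can be replaced by an ellipsoid. Our second result,
which is much easier, shows that this fails once the symmetry is broken.
(Knotted embeddings of other convex domains were found by Gutt--Usher
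\cite{GU}.)

\begin{prop}\label{prop:two}
There are convex bodies $X$, arbitrarily $C^\infty$-close to $B(1)$, such that
$\Emb(E(a,b),X)$ and $\Emb(B(c_1)\sqcup B(c_2),X)$ are disconnected for
suitable $a,b,c_1,c_2$.
\end{prop}

\begin{rmk}\rm
We do not settle the one ball question for all convex bodies. Convexity and
(\ref{eq:star}) are used only to prove Proposition~\ref{prop:fano}, which says
that the multiplicity of a holomorphic curve at a point is less than the total
rotation number of its ends. The conclusion of Theorem~\ref{thm:1} holds for
every star-shaped domain whose small nondegenerate perturbations have this
property.
\end{rmk}

\NI{\bf Inflation without a chain of spheres.}\,
We follow the plan of \cite{M}. An embedded ball is encoded by a symplectic
form on a blow up. One finds a holomorphic curve that is nearly dual to a large
multiple of this form, and inflates along it. The boundary of the target is
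preserved because the curve meets the spheres of the boundary chain in the
right proportions.

For a general domain we use punctured curves. The invariant measures of the
characteristic flow take the place of the spheres in the chain, and linking
numbers take the place of intersection numbers. Three things must then be done.

First, we need curves whose ends are evenly distributed over $Y$. These come
from a max-min invariant modelled on that of Hutchings \cite{Hu}, which we
differentiate as in Irie \cite{I} and Marques--Neves--Song \cite{MNS}. The
idea that even distribution controls linking is found in \cite{CI,BHS}.

Second, these curves must survive when the almost complex structure changes.
This is what fails for the camel. We bound their multiplicities by combining
filling by holomorphic discs \cite{BG,G,El} with Milnor's theorem on total
curvature \cite{Mi}. (Hainz--Hamenst\"adt \cite{HH} earlier related the index
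of a characteristic to its total curvature under a pinching condition.) The
bound makes the blow up of $X$ behave like a del Pezzo surface, so that we can
adapt Shevchishin's saddle point argument \cite{Sh}.

Third, we must inflate. We do this in dual form, using Sullivan's
correspondence \cite{Su} between taming forms and positive currents.\MS

\NI{\bf Organization of the paper.}
\S2 is about holomorphic curves. It begins with the proof of
Proposition~\ref{prop:two}, and then establishes the multiplicity bound and the
survival of curves. Linking numbers and currents are the subject of \S3.1 and
\S3.2. Theorem~\ref{thm:1} is proved in \S3.3.

\section{Holomorphic curves in a convex body.}

\subsection{Conventions, and the case of two balls.}

Let $X$ be a smooth domain, star-shaped about $0$. The radial Liouville form
restricts to a contact form $\la$ on $Y=\p X$, with kernel $\xi$ and Reeb field
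$R$. We identify $\R^4\less0$ with $\R\times Y$ so that $\om_0=d(e^r\la)$, and
put $V:=\int_Y\la\wedge d\la$. Thus $V=c^2$ for $B(c)$. A closed orbit $\ga$
has action $A(\ga)=\int_\ga\la$. Its rotation number $\rho(\ga)$ and
Conley--Zehnder index $CZ(\ga)$ are taken in a global trivialization of $\xi$,
and satisfy $\rho\le\lceil CZ/2\rceil$ when $\ga$ is nondegenerate. We extend
$A$ and $\rho$ linearly to sums of orbits.

Assume that $\la$ is nondegenerate. Fix an $\R$-invariant almost complex
structure $J_Y$ on $\R\times Y$ that takes $\p_r$ to $R$ and restricts to a
$d\la$-compatible structure on $\xi$. Let $\Jj(X)$ be the contractible space of
$\om_0$-tame $J$ on $\R^4$ that equal $i$ near $0$ and $J_Y$ on $\{r\ge0\}$.
Each such $J$ lifts to the complex blow up $W$ of $\R^4$ at $0$. We denote the
exceptional sphere by $E$.

A {\it simple curve} is a somewhere injective finite energy $J$-holomorphic map
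from a connected punctured surface to $\R^4$. A {\it curve} $C$ is a finite sum
of simple curves. We write $\p C$ for the sum of its asymptotic orbits, put
$A(C):=A(\p C)$, and let $m(C)$ be its multiplicity at $0$. We identify $C$
with its proper transform in $W$, so that $m(C)=C\cdot E$. Write
$\al'\preceq\al$ if there is a finite chain of $J_Y$-holomorphic curves in
$\R\times Y$ leading from $\al$ at the top to $\al'$ at the bottom. In this
case $A(\al')\le A(\al)$.

We use the following standard facts.\MS

\NI(a) (Asymptotics \cite{Si}.) Each end is a graph over a cover of an orbit
cylinder, and converges to it exponentially with all derivatives. A simple
curve is embedded outside a compact set. By the adjunction formula its genus is
bounded in terms of its asymptotic orbits.\smallskip

\NI(b) (Compactness \cite{BEHWZ}.) If $J_n\to J$, then $J_n$-curves with
boundary $\al$ have a subsequence converging to a building whose lowest level
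is a $J$-curve $C$ with $\p C\preceq\al$. Similarly, suppose that $J_n$ is
obtained from $J$ by stretching the neck along $Y$ inside a larger domain or
inside $\C P^2$. Then $J_n$-curves of bounded action or area give a $J$-curve
in the limit. Its action is at most this bound, less the area that these curves
have outside a fixed neighborhood of $X$. Multiplicities do not decrease at
points near which $J_n$ is integrable and independent of $n$.\smallskip

\NI(c) (Monotonicity.) If $J$ is standard on disjoint balls $B(a_i)$ in $X$,
and $C$ has multiplicities $m_i$ at their centers, then
$A(C)\ge\sum m_ia_i$.

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Let $(h_1,h_2,h_3):\C^2\less0\to S^2$ be the Hopf map, with
$h_1+ih_2=2z_1\bar z_2/|z|^2$ and $h_3=(|z_1|^2-|z_2|^2)/|z|^2$. For small
$\eps>0$ put
$$
X:=\bigl\{\pi|z|^2\bigl(1-\eps h_2^2-2\eps h_3^2\bigr)\le1\bigr\}.
$$
The Reeb flow covers a flow on $S^2$ whose generator is $C^1$-small. Hence the
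only orbits of action less than $3/2$ are the six Hopf circles over the
coordinate axes. They are nondegenerate, which is all that (b) requires below
this action. Their actions are $1$, $(1-\eps)^{-1}$ and $(1-2\eps)^{-1}$. The
two longest, $\ga_\pm$, are interchanged by the symmetry
$\sigma(z_1,z_2)=(z_2,z_1)$ of $X$.

Since $2h_3^2\ge4h_3-2$, the body $X$ contains an ellipsoid with axes
$(1+6\eps)^{-1}$ and $(1-2\eps)^{-1}$. So $\Int X$ contains an ellipsoid
$E(a,b)$ with $a<b<2a$ and $b>(1-\eps)^{-1}$. The first two weights of this
ellipsoid are $a$ and $b-a$, so by \cite[\S3]{M} it contains disjoint balls
with $c_1+c_2>(1-\eps)^{-1}$. It suffices to show that this packing is not
isotopic to its image under $\sigma$.

Suppose there is an isotopy. Choose a path $J_t$ that is standard on the moving
balls, equals a $\sigma$-invariant $J_Y$ outside $X$, and has
$J_1=\sigma_*J_0$. (Here no condition is imposed at $0$.) Let $I_\pm$ be the
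set of $t$ for which some $J_t$-curve with boundary $\ga_\pm$ passes through
both centers. By (c), a curve through both centers with action less than $3/2$
has boundary $\ga_+$ or $\ga_-$. Such a curve always exists: put $X$ in a
$\C P^2$ whose lines have area $5/4$, take the line through the two centers,
and stretch the neck. Hence the sets $I_\pm$ cover $[0,1]$. They are closed by
(b). They are disjoint, because $\ga_+$ and $\ga_-$ link once while the two
curves would meet at least twice. But $0\in I_+$ if and only if $1\in I_-$,
which is a contradiction.
\end{proof}

\subsection{A bound for the multiplicity.}

In the rest of \S2, $X$ is nondegenerate and satisfies (\ref{eq:star}).

\begin{prop}\label{prop:fano}
For $J\in\Jj(X)$, every simple $J$-curve has $m(C)<\rho(\p C)$.
\end{prop}

\begin{proof}
{\bf Step 1:} {\it Total curvature.}
A unit speed characteristic has $\ga'=in$ and $|\ga''|=|\Pi e|$. It is a
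trajectory of the Hamiltonian flow of the signed distance to $Y$, whose Hessian
on $TY$ is $\Pi$. Transport a Lagrangian plane $\Lambda\subset TY$ by the
linearized flow. At each time it has an orthonormal basis $e,v$. The argument
of $\det_\C(e,v)$ is the angle of $v$ in a global trivialization of
$TY/\R e\cong\xi$, and its derivative is the trace of the Hessian on $\Lambda$,
namely $\langle\Pi e,e\rangle+\langle\Pi v,v\rangle$; cf.\ \cite{RS}. So
(\ref{eq:star}) implies that the total curvature of $\p C$ is less than
$2\pi\rho(\p C)$.

Cut $C$ off at $r=L$ for large $L$, and rescale $\{r\le L\}$ to $X$. By (a), the
boundary is a link $K\subset Y$ that is $C^2$-close to $\p C$ as a parametrized
curve. Along $K$ we can join the tangent planes of $C$ to the complex lines
$\C K'$ through symplectic planes that contain $K'$ and are transverse to $Y$,
since $\om_0(w,e)>0$ for every outward vector $w$. Bend $C$ accordingly in a
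thin collar. After a further small perturbation, using the complexification of
a real analytic approximation to $K$, it is a complex curve near $Y$. We may
then change $J$ in the collar so that it is still tame, $C$ is $J$-holomorphic,
and $J=i$ near $Y$.

The average number of local maxima of a linear function on $K$ is the total
curvature of $K$ divided by $2\pi$; see \cite{Mi}. So after a unitary change of
coordinates, $x_1={\rm Re}\,z_1$ is a Morse function on $K$ with $b<\rho(\p C)$
local maxima.\MS

\NI{\bf Step 2:} {\it There is a $J$-holomorphic disc in $X$ through $0$ whose
boundary is an embedded loop in one of the spheres $Y_t:=Y\cap\{x_1=t\}$.}

Let $D=z_1(X)\subset\C$. The sphere $Y_t$ is totally real except at its two
poles, which lie over $\p D$. The complex tangencies of $Y$ cut out a foliation
on $Y_t$ minus its poles. This is transverse to the circles
$z_1={\rm const}$, so its leaves run from pole to pole and its leaf space is a
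circle. Since $Y$ is strictly pseudoconvex, the Hopf lemma shows that the
boundary of a nonconstant holomorphic disc is positively transverse to this
foliation. Thus it has positive degree over the leaf space. If the degree is
$1$ the boundary is embedded, so the disc is somewhere injective and has area
at most $\int_{Y_t}|\om_0|$.

Join $i$ to $J$ by tame structures that all equal $i$ near $Y$, and hence over
some collar $D'$ of $\p D$ with $0\notin D'$. Consider all pairs $(t,u)$ where
$u$ is a disc of degree $1$ through $0$, with boundary in $Y_t$. The map
$z_1\circ u$ sends the boundary into a line, so it has degree zero over every
point off that line. Over $D'$ it is holomorphic, and therefore locally
constant. Since $u$ passes through $0$, it must avoid $z_1^{-1}(D')$. Thus our
discs stay away from the poles, and Gromov compactness applies. There are no
sphere bubbles since $\om_0$ is exact, and no disc bubbles since the degree is
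$1$.

For the structure $i$ the function $x_1\circ u$ is harmonic, so the only such
disc is $X\cap\{z_1=0\}$, and it is regular. The usual cobordism argument gives
an odd number of discs for generic structures near $J$. By compactness there is
at least one for $J$.\MS

\NI{\bf Step 3:} {\it Counting intersections.}
This disc has no component in common with $C$, since $x_1|_K$ is Morse. If its
boundary meets $K$, translate $C$ slightly near $Y$, cutting off the
translation in a shell that contains no intersection points. All intersections
are positive, and the origin contributes at least $m(C)$. Their total number is
the intersection number in $Y$ of $K$ with a disc in $Y_t$. As $K$ crosses
$Y_t$ at most $b$ times in each direction, $m(C)\le b$.
\end{proof}

\subsection{Changing the almost complex structure.}

This section proves the following result.

\begin{prop}\label{prop:persist}
Let $J_0,J_1\in\Jj(X)$. For every $J_0$-curve $C_0$ there is a $J_1$-curve
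$C_1$ with $m(C_1)\ge m(C_0)$ and $\p C_1\preceq\p C_0$.
\end{prop}

Let $u:\Sigma\to W$ be a simple curve with ends $\ga_j$ and multiplicity $m$.
Let $Z$ be the total order of vanishing of $du$. We recall the linear theory
from Wendl \cite[\S\S2,3]{W}. The image of $du$ extends over the critical points
to a complex line bundle $T_u\subset u^*TW$. The linearized Cauchy--Riemann
operator induces an operator $D^N$ on $N_u:=u^*TW/T_u$, of index $\ind u-2Z$.
The cokernel of $D^N$ is that of the full linearization, in which the complex
structure on $\Sigma$ also varies. It consists of the decaying sections $\psi$
of $K_\Sigma\otimes N_u^*$ that solve the adjoint equation. The zeros of such a
$\psi\ne0$ are isolated and positive, and its winding number at $\ga_j$ is at
most $-\lceil CZ(\ga_j)/2\rceil$. The relative Chern number of $N_u$ is
$-m-\chi(\Sigma)-Z$. Hence Proposition~\ref{prop:fano} gives
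\begin{equation}\label{eq:zeros}
\#\psi^{-1}(0)\;\le\; Z+m-\sum\lceil CZ(\ga_j)/2\rceil\;<\;Z.
\end{equation}
In particular, immersed curves are regular.

At a critical point of $u$, choose a chart in which $J$ is standard at the
origin. Then $\bar\p u=O(|z|^3)$, so that $u=v_2z^2+v_3z^3+O(|z|^4)$. The point
is an {\it ordinary cusp} if $v_2$ and $v_3$ are independent over $\C$.

We will perturb $J$ only in a thin shell $U=\{-\eps<r<0\}$. A simple curve that
misses $U$ lies in $\{r\ge0\}$ and so is holomorphic for every $J\in\Jj(X)$. For
the others the universal moduli space is a Banach manifold, on which the
conditions $v_1=\dots=v_k=0$ on the Taylor coefficients at a marked point are
cut out transversally. The same holds for the condition $v_2\wedge v_3=0$ where
$v_1=0\ne v_2$. (See \cite{Ba,Sh}. The proof is not affected by the punctures:
an element annihilating the image of the linearization solves the adjoint
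equation away from the marked points and vanishes near an injective point in
$U$, so it is supported at the marked points.)

\begin{lemma}\label{le:open}
Let $J_t$ be a generic path. Every simple $J_{t_0}$-curve $u$ deforms to a
$J_t$-curve for all $t$ near $t_0$.
\end{lemma}

\begin{proof}
We may suppose that $u$ meets $U$ and is not regular. As the parametrized moduli
space is regular, the cokernel is spanned by one element $\psi$. Further
$\langle P,\psi\rangle\ne0$, where $P$ is the normal part of the $t$-derivative
of $\bar\p_{J_t}u$.\MS

\NI{\bf Step 1:} {\it All critical points of $u$ are ordinary cusps.}
A zero of $du$ of order $k$ has codimension $4k-2$, and a nonordinary cusp with
$k=1$ has codimension $4$. So a stratum of curves whose critical points are not
all ordinary has expected dimension at most
$$
\ind u+1-2Z-2=\ind D^N-1
$$
along the path. Now vary $J$ near an embedded point of $u$ in $U$, keeping it
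fixed on the curve but changing its normal derivative. This stays in the
stratum, and adds to $D^N$ an arbitrary zeroth order term $Q$ supported in a
small disc. The functionals $\eta\mapsto\langle Q\eta,\psi\rangle$ span
$(\ker D^N)^*$, since $\psi$ and the nonzero elements of the kernel have
isolated zeros. Therefore the curves with one-dimensional cokernel form a
submanifold of the universal stratum, of codimension
$\dim\ker D^N=\ind D^N+1$. A generic path misses it.\MS

\NI{\bf Step 2:} {\it The parameter $t$ has no local extremum at $u$.}
By (\ref{eq:zeros}) there is a cusp, say $z=0$, at which $\psi\ne0$. For
$a\in\C$ let $w$ be a vector field on $\Sigma\less0$ that is supported near $0$
and equals $a/z$ in a smaller neighborhood. Let $\phi_s$ be its local flow, and
let $j$ be the complex structure on $\Sigma$. The section $du(w)$ extends over
$0$ as a $C^1$ section, and $\mathcal L_wj$ vanishes near $0$. Together they
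lie in the kernel of the linearization. Since the parametrized problem is
regular, there is a smooth path of solutions $(u_s,j_s,t_s)$ with this initial
velocity and with $t'_0=0$.

On $\Sigma\less0$ the path $(u\circ\phi_s,\phi_s^*j,t_0)$ also consists of
solutions and has the same initial velocity. So the difference of the two
accelerations solves the linearized equation. Variations of $j$ contribute only
to $T_u$. Hence the normal part $\eta$ of
$\p_s^2u_s-\p_s^2(u\circ\phi_s)$ at $s=0$ satisfies
$$
D^N\eta+t_0''\,P=0\quad\mbox{on }\Sigma\less0.
$$
Near $0$ we have $\phi_s(z)=(z^2+2as)^{1/2}$, and therefore
$\eta=-3a^2v_3/z+O(1)$. Pair with $\psi$ and use Stokes' theorem. The only
boundary term is the residue at $0$, so
$$
t_0''\,\langle P,\psi\rangle={\rm Re}\,(\ka a^2)
$$
for a constant $\ka\ne0$. By choice of $a$ we can give $t_0''$ either sign. The
lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
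Call $J$ {\it good} if it has a curve $C$ with $m(C)\ge m(C_0)$ and
$\p C\preceq\p C_0$. By (b) this is a closed condition. Deforming the
components of a curve in $W$ changes neither $\p C$ nor $m(C)$.

Immersed curves are dense in the universal moduli space, and they are regular.
So by perturbing $J_0$ in $U$ we can make the components of $C_0$ that meet $U$
immersed, one after another. Then all structures near the perturbed $J_0$ are
good. Take a generic path from one of these to a point near $J_1$. Its good
parameters form a closed set, which is also open by Lemma~\ref{le:open}. Hence
$J_1$ is a limit of good structures, and so is good.
\end{proof}

\section{Inflating along punctured curves.}

\subsection{Linking numbers.}

Let $\ga$ be a simple closed orbit. Choose coordinates $(t,x)\in S^1\times\R^2$
near $\ga$ that induce the Seifert framing, and let $\theta_\ga$ be the rotation
number in this framing. Let $\sigma_\ga$ be a closed $1$-form on $Y\less\ga$
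that equals $d\arg x/2\pi$ near $\ga$. The function $\sigma_\ga(R)$ is bounded,
because $R$ is tangent to $\ga$. For a finite $R$-invariant measure $\mu$ define
$$
\lk(\ga,\mu):=\int_{Y\less\ga}\sigma_\ga(R)\,d\mu
+\theta_\ga\,\frac{\mu(\ga)}{A(\ga)},
$$
and extend linearly to sums of orbits. Note that
\begin{equation}\label{eq:cob}
\int_{Y\less\ga}df(R)\,d\mu=0\quad
\mbox{if $f\in C^\infty(Y\less\ga)$ and $df(R)$ is bounded.}
\end{equation}
Indeed, the time averages of $df(R)$ exist almost everywhere and vanish by
Poincar\'e recurrence.

\begin{lemma}\label{le:test}
There is a $C^3$-neighborhood of $\la$ with the following property. For each
$\de>0$ there are $f_1,\dots,f_n\in C^\infty(Y)$ such that, for every $\la'$ in
this neighborhood and every probability measure $\mu$ invariant under its Reeb
flow, some $f_j$ satisfies
$$
\int_Yf_j\,\la'\wedge d\la'\le1+\de,\qquad
\lk(\ga,\mu)\le\int_\ga f_j\la'\quad\mbox{for all closed orbits $\ga$ of $\la'$.}
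$$
\end{lemma}

\begin{proof}
Write $R$ for the Reeb field of $\la'$. All constants below are uniform in
$\la'$. Identify $Y$ with $S^3\subset\R^4$. By \cite{DG}, linking numbers in
$S^3$ are integrals of a kernel $k(x,y)\det(x,\dot x,y,\dot y)$, where $k$ is
smooth off the diagonal and is $O(|x-y|^{-3})$. Integration against this kernel
takes a closed $1$-current to a primitive of its dual $2$-form. Put
$$
G(x,y):=k(x,y)\det(x,R(x),y,R(y)).
$$
Then $|G|\le C/|x-y|$. The integral of $G(\cdot,y)$ against $\la'\wedge d\la'$
is the value on $R(y)$ of a primitive of $d\la'$, so its $\mu$-average is $1$.

Let $x(s)$ be a short arc of a trajectory whose closest point to $y$ is $x(0)$,
at distance $d$. Then $y-x(s)=O(d+s^2)$ modulo $R(x(s))$, and
$R(y)-R(x(s))=O(d+|s|)$. Hence
$$
|G(x(s),y)|\le C\Bigl(1+\frac d{(d+|s|)^2}\Bigr),
$$
and the integral over the arc is bounded independently of $d$.

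For small $\eps$ let $G_\eps$ be $G$ times a cutoff function that vanishes near
the diagonal and equals $1$ for $|x-y|\ge\eps$. Let $b_\eps(x,y)\in[0,1]$ be
smooth, equal to $1$ for $|x-y|\le2\eps$ and to $0$ for $|x-y|\ge3\eps$. Each
passage of an orbit within $\eps$ of $y$ spends time at least $\eps/C$ within
$2\eps$ of $y$. So for a suitable $C'$ the smooth function
$H:=G_\eps+C'\eps^{-1}b_\eps$ satisfies
$\int_\ga G(\cdot,y)\la'\le\int_\ga H(\cdot,y)\la'$ for $y\notin\ga$.
By (\ref{eq:cob}), the left side may be used in place of $\sigma_\ga(R)$ in the
definition of $\lk(\ga,\mu)$.

We also have $\theta_\ga\le\iint_{\ga\times\ga}H$ if $C'$ is large enough. To
see this, push $\ga$ a very small distance $d$ along a global nonvanishing
section of $\xi$ to get $\ga'$. Then $\theta_\ga\le\lk(\ga,\ga')+CA(\ga)$. The
velocity of $\ga'$ is $R+O(d)$, so the estimate above applies to
$\lk(\ga,\ga')$. The term $CA(\ga)$ is absorbed, since
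$\eps^{-1}\int_\ga b_\eps(\cdot,y)\la'\ge1/C$ for $y\in\ga$.

Thus $f_\mu:=\int H(\cdot,y)\,d\mu(y)$ satisfies the second inequality of the
lemma, and $\int f_\mu\la'\wedge d\la'\le1+C\eps^2$. Fix $\eps$ with
$C\eps^2<\de/2$. The functions $f_\mu$ are then bounded and equicontinuous, so
finitely many smooth functions suffice to approximate all of them from above.
\end{proof}

\subsection{Taming forms and currents.}

Fix a nondegenerate $X$ and $c>0$. For $J\in\Jj(X)$ let $\Aa(J)$ be the convex
set of closed $2$-forms on $W$ that tame $J$, give $E$ area $c$, and equal
$d\bigl((1-ae^{-r})\la\bigr)$ for large $r$ and some $a>0$. For such a form the
end of $W$ is symplectomorphic to a collar of $Y$ in $\Int X$. The aim of
inflation is to show that $\Aa(J)\ne\emptyset$.

A {\it positive current} $T$ is a locally finite positive measure on the bundle
of $J$-complex lines in $TW$, regarded as a functional on $2$-forms. Suppose
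that $T$ is closed. We write $\nu(T)$ for its value on a Thom form of $E$. For
almost every $r>0$ the boundary of $T|_{\{\le r\}}$ is a closed $1$-current
$T_r$ on $Y$. Since $d\la$ and $dr\wedge\la$ are nonnegative on complex lines,
$T_r(\la)$ is nonnegative and nondecreasing. Call its limit $A(T)$. For a curve
these numbers are $m(C)$ and $A(C)$.

If $A(T)<\infty$, then $T$ has uniformly bounded mass on the sets
$[r,r+1]\times Y$, and $d\la$ has finite integral on $\{r\ge0\}$. Hence along
some sequence $L\to\infty$ the averages
\begin{equation}\label{eq:mean}
\frac1{\log L}\int_1^LT_r\,\frac{dr}r
\end{equation}
converge to a closed $1$-current. If $\be(R)=0$ then
$|dr\wedge\be|\le C(d\la)^{1/2}$ on unit complex lines, so the limit vanishes
on $\be$. It therefore has the form $\be\mapsto\int\be(R)\,d\mu$ for an
invariant measure $\mu$ of mass $A(T)$. We call $\mu$ an {\it asymptotic
measure} of $T$.

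\begin{lemma}\label{le:dual}
If $\Aa(J)=\emptyset$ and $c_1>c$, there is a closed positive current $T$ with
$\nu(T)=1$ and $A(T)\le c_1$.
\end{lemma}

\begin{proof}
Let $\Om_0$ be a closed form on $W$ that gives $E$ area $c$ and equals
$(c/c_1)d\la$ on $\{r\ge0\}$. On $W_L:=\{r\le L\}$ consider the forms
$\Om_0+d\be$, where $\be$ pulls back to zero on $\p W_L$.

None of these tames $J$. For suppose that one does. Put $\varphi=1-ae^{-r}$,
with $a$ chosen so that $\varphi(L)=c/c_1$. Near $\p W_L$ our form is
$d(\varphi\la+\eta)$, where we may take $\eta=O(|r-L|)$. Multiply $\eta$ by a
cutoff function $\chi(r)$ that vanishes near $L$, equals $1$ outside a thin
collar, and has $(r-L)\chi'$ small. The resulting form is close to a convex
combination of two taming forms, and it extends by $d(\varphi\la)$ to an element
of $\Aa(J)$.

By the Hahn--Banach theorem there is therefore a nonzero positive current $T$
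on $W_L$ that annihilates all the $d\be$ and has $T(\Om_0)\le0$. It is not
supported on $\p W_L$. For otherwise the choice $\be=(r-L)\la$ would give
$T(dr\wedge\la)=0$, and then $T(dr\wedge\la+d\la)\le0$. Its restriction to the
interior is closed, and Stokes' theorem gives $T_r(\la)\le c_1\nu(T)$ for almost
all $r\in(0,L)$.

For small $\eps$ there is a closed taming form on $W$ that gives $E$ area $\eps$
and equals $\om_0$ on $\{r\ge0\}$. Its integral against $T$ over $W_r$ is
$e^rT_r(\la)-\eps\nu(T)\le(e^rc_1-\eps)\nu(T)$. Hence $\nu(T)>0$. If we normalize
so that $\nu(T)=1$, the mass of $T$ on $W_r$ is bounded independently of $L$. Now
take a weak limit as $L\to\infty$.
\end{proof}

The next lemma is the inflation step. It is proved by constructing Thom forms
for $C$ that are almost nonnegative on complex lines.

\begin{lemma}\label{le:pos}
{\rm (i)} Let $T$ be a closed positive current with $A(T)<\infty$ and asymptotic
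measure $\mu$. If $T$ has no mass on the simple curve $C$, then
$$
m(C)\,\nu(T)\le\lk(\p C,\mu).
$$
{\rm (ii)} If $\al'\preceq\al$, then $\lk(\al',\mu)\le\lk(\al,\mu)$ for every
invariant measure $\mu$.
\end{lemma}

\begin{proof}
We use the following observation. If the cooriented kernel of a decomposable
$2$-form $\tau$ is within $\de$ of a complex line, then
\begin{equation}\label{eq:lin}
\tau\ge-C\de^2|\tau|\quad\mbox{on all unit complex lines.}
\end{equation}
Indeed, up to scale $\tau$ is the pullback of the area form by a linear map to
$\C$ whose antilinear part is $O(\de)$.\MS

\NI{\bf Step 1:} {\it Frames on the ends.}
Consider an end of $C$ asymptotic to the $q$-fold cover of a simple orbit $\ga$.
In the coordinates of \S3.1, chosen so that the $x$-planes are tangent to $\xi$
along $\ga$, it is a graph $x=h(r,t)$. The equation for holomorphic graphs has
the form
$$
\p_rx-{\bf A}x=Q(x,\nabla x),
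$$
where ${\bf A}$ is the asymptotic operator and $Q$ vanishes to second order.

Fix a large prime $k$, and an integer $w$ that is not divisible by $k$ and has
$kq\theta_\ga<w\le kq\theta_\ga+2$. On the $k$-fold cover of the end, ${\bf A}$
has exactly two eigenvalues with winding number $w$, counted with multiplicity.
They are positive, and nonzero eigenfunctions never vanish; see
\cite[\S3]{HWZ}. The two eigenvalues are equal. For otherwise $\Z/k$ would act
trivially on each eigenspace, and $k$ would divide $w$. Call their common value
$\ka$. Multiplying a basis of the eigenspace by $e^{\ka r}$, we get a frame
$\Phi$ of solutions of the linear equation.\MS

\NI{\bf Step 2:} {\it The Thom form.}
Let $u:\Sigma\to W$ parametrize $C$. Choose a complement $N$ to $T_u$ and a
smooth map $F$ from a neighborhood of the zero section of $N$ to $W$ that
extends $u$ and whose fiber derivative along $\Sigma$ is the inclusion. On the
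ends take $F=(r,t,h+x)$. Near each critical point take $N$ to be a constant
plane in a chart, and $F(z,x)=u(z)+x$.

Give $N$ a metric and an orthogonal connection, both trivial near the critical
points. On each end pass to the $k$-fold cover, and change the metric and
connection there so that $\Phi$ is orthonormal and parallel outside a compact
set. Let $\vartheta$ be the angular form of the connection, with fiber integral
$1$. Let $g$ be a nondecreasing function that equals $-1$ near $0$ and $0$ on
$[1,\infty)$. Define
$$
\tau:=F_*\,d\bigl(g(|x|/\eps)\,\vartheta\bigr),
$$
where the sheets of the covers have weight $1/k$. Fix a small $\de>0$, and
truncate the $j$th end at the level $r_j$ given by $\eps e^{\ka_jr_j}=\de$. Away
from the truncations $\tau$ is a closed form. It is continuous, since near a
critical point it is a sum over the branches of a branched cover, and the
tangent planes of these branches have a common limit. After mollifying it we may
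apply Stokes' theorem to $T(\tau)$.

On each sheet, $\tau$ is the sum of the decomposable form $dg\wedge\vartheta$
and a bounded curvature term supported over a compact set. The kernel of the
first is the horizontal plane. Over a compact part of $\Sigma$ this plane is
within $O(\eps)$ of a complex line, while the form has size $O(\eps^{-2})$. So
$\tau\ge-C$ there by (\ref{eq:lin}).

On an end the tube has radius comparable to $s:=\eps e^{\ka r}$, and the form
has size $O(s^{-2})$. The horizontal leaves are the graphs of $h+\Phi y$ with
$|y|\le\eps$. They solve the nonlinear equation up to an error
$O(s(s+e^{-br}))$, where $b>0$ is a decay rate for $h$. So
$\tau\ge-C(s+e^{-br})^2$ there. Now $T$ has bounded mass on unit strips, and no
mass on $C$. Therefore
\begin{equation}\label{eq:low}
T(\tau)\ge-C\de^2-o(1)\quad\mbox{as }\eps\to0.
\end{equation}

\NI{\bf Step 3:} {\it Stokes' theorem.}
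As $\eps\to0$, the restriction to $\{r_j\}\times Y$ of the form on the $j$th end
converges smoothly to a closed form $d\be_j$ on $Y$, supported within $O(\de)$
of the orbit. If we continue each end as a closed form up to a common level,
then $\tau$ plus $m(C)$ times a Thom form of $E$ is exact. Apply Stokes' theorem
to this sum, and again to each of the added pieces. This gives
$$
T(\tau)=\sum_jT_{r_j}\bigl(\be_j+o(1)\bigr)-m(C)\nu(T).
$$
Here $r_j=\ell/\ka_j$ with $\ell=\log(\de/\eps)$. Average over $\ell$ as in
(\ref{eq:mean}). The limit of these averages is not changed by rescaling $r$, so
(\ref{eq:low}) gives
$$
m(C)\nu(T)\le\sum_j\int\be_j(R)\,d\mu+C\de^2.
$$

Consider one end, in the notation of Step 1. On $Y\less\ga$ the form $\be_j$
differs by an exact form from $q\sigma_\ga+\frac1k\sum g\vartheta$, where the sum
is over the sheets. The last term is bounded on $R$ uniformly in $\de$, and its
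support shrinks to $\ga$. Also $\int_\ga\be_j=w/k$, since each horizontal leaf
links $\ga$ exactly $w$ times. So by (\ref{eq:cob}), as $\de\to0$,
$$
\int\be_j(R)\,d\mu\;\longrightarrow\;
q\int_{Y\less\ga}\sigma_\ga(R)\,d\mu+\frac wk\,\frac{\mu(\ga)}{A(\ga)}.
$$
Since $w/k\to q\theta_\ga$ as $k\to\infty$, this proves (i).

For (ii) it is enough to consider one simple curve in $\R\times Y$ other than an
orbit cylinder. Let $T$ be the $\R$-invariant current all of whose slices are
$R\mu$. It has no mass on the curve, since otherwise it would have equal mass on
each of its translates. Now repeat the argument. At a negative end take
$kq\theta_\ga-2\le w<kq\theta_\ga$, so that $\ka<0$ and the tube again widens
toward the puncture. These ends enter Stokes' formula with a minus sign, and
there is no term from $E$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}.}

The main point is the following.

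\begin{prop}\label{prop:main}
Let $X$ satisfy (\ref{eq:star}). Suppose that $c_2>c$ and that there is an
embedding $\io:B(c_2)\to\Int X$ equal to the identity near $0$. Then there are
nondegenerate $X'$, arbitrarily $C^\infty$-close to $X$, such that
$\Aa(J)\ne\emptyset$ for all $J\in\Jj(X')$.
\end{prop}

\begin{proof}
Fix $c_1\in(c,c_2)$ and $\de>0$ with
\begin{equation}\label{eq:de}
1+\de+\de V<c_2/c_1.
\end{equation}
Take $f_1,\dots,f_n$ from Lemma~\ref{le:test}. For $y$ in a small cube about
$0\in\R^n$, choose a smooth family of contact forms $\la_y=e^{h_y}\la$ close to
$\la$, all of volume $V$, such that
$$
\Bigl|\p_jh_y-f_j+\frac1V\int_Yf_j\,\la_y\wedge d\la_y\Bigr|\le\de
$$
and $\la_y$ is nondegenerate for almost every $y$. To do this, start from
$h_y=\sum y_jf_j$, perturb the family generically as in \cite{I}, and add
constants to fix the volume. The corresponding bodies $X_y$ satisfy
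(\ref{eq:star}) and contain the image of $\io$ in their interiors.

Let $N$ be a positive integer. A {\it configuration} in a nondegenerate
star-shaped domain $X'$ consists of $J\in\Jj(X')$, finitely many distinct points
$p_i\in\Int X'\less0$ near which $J$ is integrable, and positive integers $m_i$
with
$$
\sum m_i(m_i+1)\le N^2(V-c_2^2).
$$
Define $s_N(X'):=\sup\inf A(C)$. The supremum is over all configurations. The
infimum is over $J$-curves that have $m(C)\ge\lfloor Nc_2\rfloor$ and
multiplicity at least $m_i$ at each $p_i$. Write $s_N(y):=s_N(X_y)$.\MS

\NI{\bf Claim 1:} {\it $s_N$ is finite, and $s_N(y)/N\to V$ for each
nondegenerate $X_y$.}\MS

Given $\eps>0$, pack $X_y\less\io(B(c_2))$ with finitely many balls $B(a_i)$
such that $\sum a_i^2>V-c_2^2-\eps$. Take $J$ standard on these and on the image
of $\io$, and put $m_i=\lfloor Na_i\rfloor-1$. By (c) we get
$s_N(y)\ge N(V-\eps)-O(1)$.

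For the upper bound put $X_y$ in a $\C P^2$ whose lines have area $b$. Pack its
complement with balls $B(b_l)$ such that $\sum b_l^2>b^2-V-\eps$. Recall that
for any tame $J$ on $\C P^2$ that is integrable near given points, there is a
$J$-holomorphic cycle of degree $d\ge1$ with multiplicities at least $n_i$ at
these points, provided that $d(d+3)\ge\sum n_i(n_i+1)$. This follows from wall
crossing and Taubes' theorem on the blow up \cite{T,LL}, and it is also the
source of the curves in \cite{M}. Apply it to a given configuration, with
additional multiplicities $\lfloor Nb_l\rfloor$ at the centers of the outer
balls. We may take $d=Nb+O(1)$, uniformly over all configurations. Stretching
the neck, we find by (b) that
$$
s_N(y)\le db-\sum\lfloor Nb_l\rfloor b_l\le N(V+\eps)+O(1).
$$
This proves Claim 1.\MS

There are only finitely many sums of orbits below a given action. So for each
nondegenerate $X_y$ there is a curve $C_N$, for some element of $\Jj(X_y)$, with
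$$
m(C_N)\ge\lfloor Nc_2\rfloor,\qquad A(C_N)=s_N(y).
$$
By (b), $s_N$ is monotone under inclusion of one domain in the interior of
another, and it scales like an area. Hence the functions $s_N(y)/N$ extend to
uniformly Lipschitz functions on the cube.

Near a nondegenerate parameter the finitely many relevant sums of orbits vary
smoothly, and $s_N$ is everywhere equal to the action of one of them. Two
Lipschitz functions have the same derivative at almost every point where they
agree. So the first variation formula for the action gives, for almost every $y$
and all $N$ and $j$,
\begin{equation}\label{eq:der}
\p_js_N(y)=\int_{\p C_N}(\p_jh_y)\,\la_y.
\end{equation}

\NI{\bf Claim 2:} {\it Suppose that $X_y$ is nondegenerate and that
$\Aa(J)=\emptyset$ for some $J\in\Jj(X_y)$. Then there is an invariant
probability measure $\mu$ with $\lk(\p C_N,\mu)\ge\lfloor Nc_2\rfloor/c_1$ for
all $N$.}\MS

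By Proposition~\ref{prop:persist} there are $J$-curves $C'_N$ with
$m(C_N')\ge\lfloor Nc_2\rfloor$ and $\p C_N'\preceq\p C_N$. Let
$D_1,D_2,\dots$ be all their distinct components. Applying the same proposition
to pass from $J$ to a structure that is standard on the image of $\io$, we see
from (c) that
$$
A(D_i)\ge c_2\,m(D_i).
$$

Take $T$ from Lemma~\ref{le:dual}. The restriction of a closed positive current
to an irreducible $J$-holomorphic curve is a constant multiple of that curve
\cite{Elk}. So $T=T'+\sum t_iD_i$, where $t_i\ge0$ and $T'$ is a closed positive
current with no mass on any $D_i$. If $M:=\sum t_im(D_i)$, then
$$
\nu(T')=1-M,\qquad 0\le A(T')\le c_1-c_2M.
$$
Since $c_1<c_2$, it follows that $\nu(T')>0$ and $A(T')\le c_1\nu(T')$. Let
$\mu'$ be an asymptotic measure of $T'$. By Lemma~\ref{le:pos},
$$
\lfloor Nc_2\rfloor\,\nu(T')\le\lk(\p C_N',\mu')\le\lk(\p C_N,\mu').
$$
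In particular $\mu'\ne0$. Dividing by its mass $A(T')$ proves Claim 2.\MS

Now suppose that the hypothesis of Claim 2 holds for every nondegenerate $X_y$.
Combine the claim with Lemma~\ref{le:test} and (\ref{eq:der}). For almost every
$y$ we get an index $j$, independent of $N$, such that
$$
\p_js_N(y)\ge\frac{\lfloor Nc_2\rfloor}{c_1}
-s_N(y)\Bigl(\frac{1+\de}V+\de\Bigr)\quad\mbox{for all }N.
$$
For some $j$ these inequalities hold on a set of positive measure. By Claim 1
and (\ref{eq:de}), the lower limit of $\p_js_N/N$ on that set is bounded below
by a positive constant. But the functions $s_N/N$ are uniformly Lipschitz and
converge to a constant, so their derivatives tend to zero in the weak-$*$
topology of $L^\infty$. This contradicts Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Precomposition with $U(2)$ shows that $\io\mapsto d\io(0)$ is surjective on
homotopy groups. So it suffices to contract a family $\io_s$, $s\in S^k$,
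$k\ge0$, whose derivatives at $0$ form a nullhomotopic family. By isotopy
extension and rescaling near the origin, we may assume that each $\io_s$ is the
identity near $0$. The family extends to $B(c_2)$ for some $c_2>c$. Apply
Proposition~\ref{prop:main} to a slightly shrunken copy of $X$. We obtain
$X'\subset X$, containing all these balls in its interior, such that
$\Aa(J)\ne\emptyset$ for all $J\in\Jj(X')$.

Choose $J_s\in\Jj(X')$ to be standard on $\io_s(B(c_2))$ and equal to $J_Y$ on
$\{r\ge-\eps\}$. Blowing up $\io_s(B(c))$ gives a form on the part $\{r<0\}$ of
$W$ that tames $J_s$; see \cite{MP}. If we stretch $(-\eps,0)$ to
$(-\eps,\infty)$, this becomes an element $\Om_s\in\Aa(J_s)$. Extend $J_s$ over
the disc $D^{k+1}$. The sets $\Aa(J_s)$ are nonempty and convex, and taming is
an open condition. So a partition of unity extends $\Om_s$ over $D^{k+1}$ as
well.

Now blow down $E$ in this family. The germs along $E$ of symplectomorphisms of
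the standard blow up that preserve $E$ form a group weakly equivalent to $U(2)$;
cf.\ \cite{LP}. Hence we get a smooth family of symplectic manifolds $Z_s$,
$s\in D^{k+1}$, with embeddings $j_s:B(c)\to Z_s$, such that
$$
(Z_s,j_s)=(\Int X',\io_s\circ g_s)\quad\mbox{for }s\in S^k,
$$
where $g_s\in U(2)$. The end of each $Z_s$ is identified with the end of
$\Int X'$. Since $H^2_c(Z_s)=0$, Moser's argument extends these identifications
to a family of symplectomorphisms $Z_s\to\Int X'$. Over $S^k$ these are
compactly supported symplectomorphisms of the star-shaped domain $\Int X'$. By
Gromov's theorem the group of such maps is contractible
\cite{G}, \cite[\S9.5]{MS}.

Therefore $\io_s\circ g_s$ is homotopic to a constant family. Taking derivatives
at $0$ shows that $g_s$ is nullhomotopic. Hence so is $\io_s$.
\end{proof}

\end{document}
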